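# Kingman's bound for the multi-server queue under two moments

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every stable first-come-first-served $GI/GI/n$ queue with finite variances, we prove that the mean queue length is at most
$$\frac{c_A^2+c_S^2+0.18\,(1+c_S^2)}{2(1-\rho)} .$$
The best previous general bound that is uniform in $n$ needs more than two moments and has a constant above $10^{21}$. The term $0.18(1+c_S^2)$ can be replaced by $O(c_S)$ when $c_S$ is small, and by zero when service times have increasing mean residual life. It cannot be dropped in general: Daley's conjectured inequality fails for every $n\ge2$. We deduce that the worst case of $(1-\rho)$ times the mean queue length has exact order $c_A^2+c_S+c_S^2$. The proof uses a monotone coupling and the always-busy server, which also appears in the perfect sampler of Blanchet, Dong and Pei.

## 1. Introduction

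Consider a first-come-first-served queue with $n$ servers. Interarrival times and service times are independent i.i.d. sequences, distributed as strictly positive variables $A$ and $S$ with finite variance. Choose the time unit so that $ES=1$, and put
$$\lambda=1/EA,\qquad \rho=\lambda/n<1,\qquad c_A^2=\operatorname{Var}(\lambda A),\qquad c_S^2=\operatorname{Var}S .$$
Let $W$ be the stationary waiting time. Then $L=\lambda EW$ is the stationary mean number of customers waiting.

For $n=1$, Kingman's bound [12] gives
$$L\le \frac{c_A^2+c_S^2}{2(1-\rho)}. \tag{1}$$
It is a long-standing question whether (1), or any two-moment bound of this form, holds for all $n$. Daley conjectured that (1) itself does; see [6] and the account in [14, §1].

### Best previously known results

- Comparison with cyclic assignment of customers (Wolff [17]) gives $L\le (c_A^2+n\rho^2c_S^2)/(2(1-\rho))$. This uses only two moments, but it grows with $n$.

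- Li and Goldberg [14], building on Gamarnik and Goldberg [7], proved the first general bound that is uniform in $n$. For $0<\epsilon<1/2$,
$$(1-\rho)L\le 2.1\times10^{21}\,\epsilon^{-4}\,ES^2\big((ES^2)^{1+\epsilon}+ES^{2+\epsilon}\big)+49(1+c_A^2).$$
They also bound the queue-length tail and the probability that all servers are busy. They leave open whether the blow-up of their bounds as $\epsilon\downarrow0$ is fundamental.

- Hong [9] obtained small constants for non-lattice $S$ when $R_{\max}=\sup_t E[S-t\mid S\ge t]$ is finite, which forces an exponential tail. For Poisson arrivals the bound is $L\le R_{\max}/(1-\rho)$.

### New results

Let $S'$ be an independent copy of $S$, and let $H(x)=E(S-x)^+$ for $x\ge0$. Define
$$\kappa_1=\int_0^\infty \min\{H(x),1-H(x)\}^2\,dx,\qquad \kappa_2=ES^2\cdot E|S-S'| .$$
We say that $S$ is IMRL (has increasing mean residual life) if $E[S-t\mid S>t]$ is nondecreasing in $t\geq 0$. This class contains all laws with decreasing failure rate, and so all mixtures of exponentials.

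**Theorem 1.** Let $\kappa=0$ if $S$ is IMRL, and $\kappa=\min(\kappa_1,\kappa_2)$ otherwise. For every $n$ and every $\rho<1$,
$$L\le\frac{c_A^2+\rho\,(c_S^2+\kappa)}{2(1-\rho)}. \tag{2}$$
Moreover,
$$\kappa\le(1+c_S^2)\min\{0.18,\ \sqrt2\,c_S\}. \tag{3}$$

Thus (1) holds for all $n$ when $S$ is IMRL. For every $M/GI/n$ queue it holds up to a factor of $1.18$:
$$L\le1.18\,\frac{1+c_S^2}{2(1-\rho)}.$$
Hong's bound can be slightly smaller for some laws. However, $R_{\max}\ge(1+c_S^2)/2$, so the last bound never exceeds Hong's by more than 18%. It also remains finite when $R_{\max}=\infty$.

**Theorem 2.** For every $n\ge2$, inequality (1) is false. Given any $C<n$, there is a $D/GI/n$ queue with two-point service times in which $L$ exceeds $C$ times the right side of (1).

**Theorem 3.** Let $\Psi(\alpha,\beta)$ be the supremum of $(1-\rho)L$ over all $n$ and all stable $GI/GI/n$ queues with $c_A\le\alpha$ and $c_S\le\beta$. Then
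$$\tfrac1{66}(\alpha^2+\beta+\beta^2)\le\Psi(\alpha,\beta)\le\tfrac34(\alpha^2+\beta+\beta^2).$$

We also obtain the two-moment endpoint of the Li–Goldberg tail bounds. So the blow-up at $\epsilon=0$ is not fundamental.

**Corollary 4.** Let $K=(c_A^2+c_S^2+\kappa)/2$, and let $Q$ be the stationary number waiting. Then $P(Q\ge x/(1-\rho))\le K/x$ for $x>0$. If $n(1-\rho)\ge2$, then
$$P(\text{all servers are busy})\le \frac{16K}{3n(1-\rho)^2}.$$

### Method

Blanchet, Dong and Pei [2] couple the queue monotonically with a vacation system whose servers never idle, so that each server is a stationary renewal process. The same system is used as a pathwise upper bound in [7, 9, 14].

We use the always-busy server as a *compensator* inside the original queue. A classical identity reduces the problem to the covariance between the work in service and the number of idle servers. The renewal function of the always-busy server splits this work into a linear filter of the number of busy servers and a martingale noise.

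The filter contributes a negative quadratic form, whose symbol involves the spectrum of the stationary always-busy server. One part of the noise has a favourable sign, by monotone coupling. The other part carries that same spectrum as a factor, so the quadratic form absorbs it at a cost proportional to $\kappa_1$.

### Published results used

Let $U(x)=\sum_{k\ge0}P(S_1+\dots+S_k\le x)$, which vanishes for $x<0$. Put
$$r(x)=U(x)-x,\qquad x\in\mathbb R .$$
By Wald's identity, $r(x)$ is the mean time from $x$ to the next renewal of an always-busy server whose first renewal is at $0$. In particular $r\ge0$. The renewal equation is
$$U(x)-EU(x-S)=\mathbf 1\{x\ge0\}. \tag{4}$$

Besides basic Palm calculus [1], we use the following.

- **(F1)** If $\rho<1$ and $ES^2<\infty$, then $EW<\infty$ (Kiefer and Wolfowitz [11]).
- **(F2)** $r(x)\le ES^2$ for $x\ge0$ (Lorden [15]).
- **(F3)** If $S$ is IMRL, then $r$ is nondecreasing on $[0,\infty)$ (Brown [4]).
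- **(F4)** Two jointly stationary, mean-square continuous processes have a nonnegative definite $2\times2$ matrix of spectral measures (Cramér [5]).
- **(F5)** Let $n=1$, and fix the laws of $\lambda A$ and $S$, not both degenerate. As $\rho\uparrow1$, $(1-\rho)W$ converges in law to an exponential variable with mean $(c_A^2+c_S^2)/2$ (Kingman [13]).

## 2. The stationary queue and the coupling

Under $P$, let $\dots<t_0\le0<t_1<\cdots$ be the stationary renewal arrival process, with independent i.i.d. service times $S_j$. Put $A_j=t_{j+1}-t_j$. Under the Palm measure $P^0$ we have $t_0=0$, and $(A_j)$, $(S_j)$ are independent i.i.d. sequences.

If only customers $j\ge m$ are admitted, the service start times satisfy
$$\tau_j^m=\max\big\{t_j,\ \text{the $n$-th largest of }(\tau_i^m+S_i)_{m\le i<j}\big\}. \tag{5}$$
The second entry is omitted if $j-m<n$. By induction, $\tau_j^m$ is continuous and nondecreasing in each service time, and it does not depend on $S_i$ for $i\ge j$. As $m\to-\infty$ it increases to a limit $\tau_j$. Under $P^0$, $\tau_0$ has the law of $W$, so these limits are finite by (F1).

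Define
$$N(t)=\#\{j:t_j\le t<\tau_j+S_j\},\qquad Q(t)=\#\{j:t_j\le t<\tau_j\}.$$
These are increasing limits of the corresponding counts in the truncated systems, so $Q=(N-n)^+$. The numbers of busy and idle servers are
$$B(t)=\#\{j:\tau_j\le t<\tau_j+S_j\}=\min(N(t),n),\qquad I(t)=n-B(t).$$
All these processes are stationary and right-continuous. An omitted time argument means $t=0$. Campbell's formula gives
$$EQ=L,\qquad EB=\lambda,\qquad EI=\delta:=n-\lambda=n(1-\rho).$$

Let $I^s$ be the idle-server process when $S_0$ is replaced by $s>0$ and all other input is unchanged. Put
$$y(u,s)=E^0\,I^s(\tau_0+u),\qquad u\in\mathbb R .$$

**Lemma 5 (monotone coupling).** For $0<s<s'$:

(a) $y(u,s)\ge y(u,s')$ for all $u$;

(b) $y(u,s)=y(u,s')$ if $u<s$;

(c) $\int_{\mathbb R}\big(y(u,s)-y(u,s')\big)\,du\le s'-s$.

*Proof.* First compare the two systems truncated at $m\le0$. By (5), every departure time with $s'$ is at least the corresponding one with $s$. Hence $I^s\ge I^{s'}$. The two idle processes agree before time $\tau_0^m+s$.

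For $t\ge0$, the integral $\int_{-\infty}^t(I^s-I^{s'})$ is the extra work completed by time $t$ in the system with $s'$. This equals $s'-s$ minus the extra work remaining at time $t$. The latter is nonnegative, because a customer $j$ who has arrived has remaining work $\min\{S_j,(\tau_j^m+S_j-t)^+\}$. So $\int_{\mathbb R}(I^s-I^{s'})\le s'-s$.

Now let $m\to-\infty$. The idle processes converge pointwise and $\tau_0^m\uparrow\tau_0$. All three pathwise statements persist, the last by Fatou's lemma. Shift time by $\tau_0$, which does not depend on $s$, and take expectations. ∎

Call a measurable function $g(u,s)$ a *centred kernel* if $Eg(u,S)=0$ for every $u$ and $\int_{\mathbb R}E|g(u,S)|\,du<\infty$. For such $g$, set
$$Z_g(t)=\sum_j g(t-\tau_j,S_j).$$
Martingale sums indexed by service starts are familiar from many-server limit theory; see for example [10, 16].

**Lemma 6.** For each $t$ the sum converges absolutely almost surely. The process $Z_g$ is stationary with mean zero, and
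$$\operatorname{Cov}(Z_g,I)=\lambda\int_{\mathbb R}E[g(u,S)\,y(u,S)]\,du. \tag{6}$$
If $g$ is also bounded, then $Z_g$ is square integrable and has spectral measure
$$\frac{\lambda}{2\pi}\,E|\hat g(\omega,S)|^2\,d\omega,\qquad\text{where } \hat g(\omega,s)=\int e^{-i\omega u}g(u,s)\,du. \tag{7}$$

*Proof.* Campbell's formula, followed by a shift of the integration variable by $\tau_0$, gives
$$E\sum_j|g(-\tau_j,S_j)|=\lambda\int E|g(u,S)|\,du<\infty .$$
In the same way, $EZ_g=0$ and
$$E[Z_gI]=\lambda\int E^0[g(u,S_0)\,I(\tau_0+u)]\,du .$$
Since $S_0$ is independent of the rest of the input, conditioning on $S_0$ gives (6).

Let $g$ be bounded, so that $\int Eg(u,S)^2\,du<\infty$. Given the arrivals and $(S_l)_{l<j}$, the time $\tau_j$ is known and $g(t-\tau_j,S_j)$ has mean zero. Hence terms with different indices are orthogonal, even when evaluated at different times. Campbell's formula for the diagonal terms gives
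$$E[Z_g(t)Z_g(0)]=\lambda\int E[g(u+t,S)\,g(u,S)]\,du .$$
Plancherel's theorem now yields (7). ∎

## 3. The work identity

Let
$$R(t)=\sum_{j:\,\tau_j\le t}(\tau_j+S_j-t)^+$$
be the remaining work of the customers in service. Let $\xi(t)$ be $\lambda$ times the time from $t$ to the next arrival. Then $ER=\lambda ES^2/2$. The variable $\xi$ has density $P(\lambda A>x)\le1$ on $(0,\infty)$, and its mean is $(1+c_A^2)/2$.

Identities like the next one are classical [6, 8, 14]. The correction by a residual arrival time is standard in the basic adjoint relationship method [3, 9]. We include a proof that needs only two moments.

**Lemma 7.**
$$\delta L=\tfrac\lambda2(c_A^2+c_S^2)+\operatorname{Cov}(R,I)-\operatorname{Cov}(\xi,I).$$

*Proof.* Let $V(t)=\sum_jS_j\mathbf 1\{t_j\le t<\tau_j\}$ be the work waiting in the queue. Then $EV=\lambda E^0[S_0\tau_0]=L$. Also $VI=0$, so $\operatorname{Cov}(V,I)=-\delta L$.

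Put $T=V+R$ and $Y=T-\xi$. Both are integrable. Between arrivals, $Y$ has slope $\lambda-B=I-\delta$. At $t_j$ it jumps from the value $T(t_j-)$ by the amount $\Delta_j=S_j-\lambda A_j$. Therefore
$$Y(1)^2-Y(0)^2=2\int_0^1Y(t)(I(t)-\delta)\,dt+\sum_{0<t_j\le1}\big(2T(t_j-)\Delta_j+\Delta_j^2\big). \tag{8}$$

Under $P^0$, the pair $(A_0,S_0)$ is independent of $T(0-)$. Moreover $E^0\Delta_0=0$ and $E^0\Delta_0^2=c_A^2+c_S^2$. Since $T(t)\ge T(0-)-nt$ for $t\geq0$, Palm inversion gives
$$ET=\lambda E^0\int_0^{A_0}T(t)\,dt\ \ge\ E^0T(0-)-\tfrac12\lambda nEA^2 .$$
So $E^0T(0-)<\infty$. The right side of (8) is thus integrable, with mean $2\operatorname{Cov}(Y,I)+\lambda(c_A^2+c_S^2)$.

The left side of (8) is then an integrable difference of two identically distributed variables, and so has mean zero. To see this, truncate both variables at level $M$ and let $M\to\infty$ by dominated convergence. Substituting $Y=V+R-\xi$ completes the proof. ∎

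**Lemma 8.** $\ -\operatorname{Cov}(\xi,I)\le\frac12\operatorname{Var}I+\frac12\delta c_A^2$.

*Proof.* Let $q_k=P(I\ge k)$ for $1\le k\le n$, so that $\sum_kq_k=\delta$. Since $\xi\ge0$ has density at most one, $E[\xi;I\ge k]\ge q_k^2/2$. Also
$$\operatorname{Var}I=\sum_{k,l}\big(\min(q_k,q_l)-q_kq_l\big)\ge\sum_kq_k(1-q_k).$$
Hence $E[\xi I]+\frac12\operatorname{Var}I\ge\delta/2$. Now subtract $E\xi\,EI=\delta(1+c_A^2)/2$. ∎

## 4. The always-busy server as a compensator

In Sections 4 and 5 we assume:

**(R)** The signed measure $h(dx)=U(dx)-\mathbf 1\{x\ge0\}\,dx$ has finite total variation $\|h\|$.

No estimate will depend on $\|h\|$, and Section 6 removes the assumption.

Let $\varphi(\omega)=Ee^{-i\omega S}$ and $\hat h(\omega)=\int e^{-i\omega x}h(dx)$. For $\operatorname{Re}z>0$, equation (4) gives
$$\Big(\int e^{-zx}h(dx)+\frac1z\Big)\big(1-Ee^{-zS}\big)=1 .$$
Let $z\to i\omega$ with $\omega\ne0$. We find that $\varphi(\omega)\ne1$ and $\hat h=(1-\varphi)^{-1}-(i\omega)^{-1}$. So the bounded continuous function $b=2\operatorname{Re}\hat h-1$ satisfies
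$$b(\omega)=\frac{1-|\varphi(\omega)|^2}{|1-\varphi(\omega)|^2}\qquad(\omega\ne0). \tag{9}$$
In particular $b\ge0$ everywhere. Up to normalisation, $b$ is the Bartlett spectral density of the stationary always-busy server.

The process $I$ is bounded and right-continuous, hence mean-square continuous. Let $\mu$ be its spectral measure, so that $\operatorname{Cov}(I(t),I(0))=\int e^{i\omega t}\mu(d\omega)$.

**Lemma 9.** The function
$$\psi(u,s)=\mathbf 1\{u\ge0\}\big(r(u-s)-r(u)\big)$$
is a centred kernel, and
$$\operatorname{Cov}(R,I)=\operatorname{Cov}(Z_\psi,I)-\tfrac12\operatorname{Var}I-\tfrac12\int b\,d\mu .$$

*Proof.* By (4) and $ES=1$, we have $Er(u-S)=r(u)$ for $u\ge0$. Thus $E\psi(u,S)=0$.

Since $h((-\infty,x])=r(x)-(-x)^+$ for all real $x$,
$$\psi(u,s)=\mathbf 1\{u\ge0\}(s-u)^+-h\big((u-s,u]\big). \tag{10}$$
Hence $\int E|\psi(u,S)|\,du\le ES^2/2+\|h\|<\infty$.

Put $(u,s)=(-\tau_j,S_j)$ in (10) and sum over $j$. Customer $j$ is in service at time $-x$ exactly when $x\in(u-s,u]$. Therefore
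$$R(0)=Z_\psi(0)+\int B(-x)\,h(dx).$$
Because $B=n-I$, the covariance of the last integral with $I(0)$ is
$$-\int\operatorname{Re}\hat h\,d\mu=-\tfrac12\int(1+b)\,d\mu .$$
Finally, $\mu(\mathbb R)=\operatorname{Var}I$. ∎

When Lemmas 7, 8 and 9 are combined, the terms $\frac12\operatorname{Var}I$ cancel. As $\lambda+\delta=n$, we obtain
$$\delta L\le\tfrac12\big(nc_A^2+\lambda c_S^2\big)+\Gamma,\qquad \Gamma:=\operatorname{Cov}(Z_\psi,I)-\tfrac12\int b\,d\mu. \tag{11}$$
Dividing by $\delta=n(1-\rho)$ shows that (2) follows from $\Gamma\le\lambda\kappa/2$.

## 5. Three bounds on $\Gamma$

**Proposition 10.** Under (R), $\ \Gamma\le\lambda\kappa_1/2$.

*Proof.* The function $H$ is continuous and decreases from $1$ to $0$. Choose $a>0$ with $H(a)=1/2$. A stationary always-busy server observed from time $-a$ has, on average, $(x+a)^+$ renewals by time $x$. Compare it with the server started at $0$ by setting
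$$p(x)=U(x)-(x+a)^+ .$$
This is the distribution function of the finite signed measure $\nu=h-\mathbf 1_{[-a,0)}(x)\,dx$. Define
$$D_s(u)=p(u)-p(u-s),\qquad w(u)=ED_S(u),\qquad g(u,s)=w(u)-D_s(u).$$
We have $|D_s|\le\|\nu\|$ and $\int|D_s|\le s\|\nu\|$. So $g$ is a bounded centred kernel and $w\in L^1\cap L^2$.

*Step 1: the monotone part.* For $u\ge0$, the difference $\psi(u,s)-g(u,s)$ is a function of $u$ alone plus
$$r(u-s)-p(u-s)=\max(a,\,s-u).$$
It is therefore nondecreasing in $s$. It also has mean zero at $s=S$, while $y(u,s)$ is nonincreasing in $s$ by Lemma 5(a). Chebyshev's association inequality gives
$$E\big[(\psi-g)(u,S)\,y(u,S)\big]\le0 .$$
For $u<0$ this expectation is zero, because $y(u,\cdot)$ is constant by Lemma 5(b). By (6),
$$\operatorname{Cov}(Z_\psi,I)\le\operatorname{Cov}(Z_g,I). \tag{12}$$

*Step 2: the spectrum of the rest.* For $\omega\ne0$ we have $\hat D_s=\hat\nu\,(1-e^{-i\omega s})/(i\omega)$. Hence
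$$\hat w=\hat\nu\,\frac{1-\varphi}{i\omega},\qquad \hat g(\omega,s)=\hat\nu\,\frac{e^{-i\omega s}-\varphi}{i\omega}.$$
Since $E|e^{-i\omega S}-\varphi|^2=1-|\varphi|^2$, equation (9) gives
$$E|\hat g(\omega,S)|^2=b(\omega)\,|\hat w(\omega)|^2 .$$
By (7), $Z_g$ has spectral measure $b\,d\sigma$, where
$$\sigma(d\omega)=\frac{\lambda}{2\pi}|\hat w(\omega)|^2\,d\omega,\qquad \sigma(\mathbb R)=\lambda\int w^2 .$$

Let $f_\sigma$ and $f_\mu$ be the densities of $\sigma$ and $\mu$ with respect to $\sigma+\mu$. By (F4), the cross-spectral measure of $Z_g$ and $I$ has a density with respect to $\sigma+\mu$ whose modulus is at most
$$\sqrt{b f_\sigma f_\mu}\le\tfrac12f_\sigma+\tfrac12bf_\mu .$$
Integrating,
$$\operatorname{Cov}(Z_g,I)\le\tfrac\lambda2\int w^2+\tfrac12\int b\,d\mu. \tag{13}$$

*Step 3: computing $w$.* By (4),
$$w(u)=\mathbf 1\{u\ge0\}-E\min\{S,(u+a)^+\}.$$
Also $E\min(S,x)=1-H(x)$ for $x\ge0$. Thus $w(u)$ equals $0$ for $u<-a$, equals $H(u+a)-1$ for $-a\le u<0$, and equals $H(u+a)$ for $u\ge0$. By the choice of $a$, $\int w^2=\kappa_1$. Now combine (12) and (13). ∎

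**Proposition 11.** Under (R), $\ \Gamma\le\lambda\kappa_2/2$.

*Proof.* Since $b\ge0$, we have $\Gamma\le\operatorname{Cov}(Z_\psi,I)$. For $u\ge0$, symmetrisation gives
$$E[\psi(u,S)y(u,S)]=E\Big[\mathbf 1\{S<S'\}\big(r(u-S)-r(u-S')\big)\big(y(u,S)-y(u,S')\big)\Big].$$
On $\{S<S'\}$, Lemma 5(a,b) shows that the last factor is nonnegative and vanishes unless $u\ge S$. When $u\ge S$, (F2) and $r\ge0$ give $r(u-S)-r(u-S')\le ES^2$. Integrating over $u$ and using (6) and Lemma 5(c),
$$\operatorname{Cov}(Z_\psi,I)\le\lambda\,ES^2\,E(S'-S)^+=\lambda\kappa_2/2. \qquad ∎$$

**Proposition 12.** If $S$ is IMRL, then (R) holds and $\Gamma\le0$.

*Proof.* By (F2) and (F3), $r$ is bounded and nondecreasing on $[0,\infty)$. This gives (R).

Fix $u\ge0$. Since $\psi$ is centred,
$$E[\psi(u,S)y(u,S)]=E\big[(r(u-S)-r(u))\,(y(u,S)-y(u,u+1))\big].$$
If $S>u$, the second factor is zero by Lemma 5(b). If $S\le u$, the second factor is nonnegative by Lemma 5(a) and the first is nonpositive by (F3). Hence $\Gamma\le\operatorname{Cov}(Z_\psi,I)\le0$. ∎

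## 6. Proof of Theorem 1

Inequality (11) and Propositions 10–12 prove (2) for IMRL service times. They also prove (2) with $\kappa=\min(\kappa_1,\kappa_2)$ whenever (R) holds.

**Removing (R).** Let $J_k=\min(\lceil kS\rceil,k^2)$. Given $S$, let $\tilde S^{(k)}$ be a sum of $J_k$ independent exponential variables of rate $k$. Then $J_k/k\to S$ in $L^2$, and
$$E\big(\tilde S^{(k)}-J_k/k\big)^2=EJ_k/k^2\to0 .$$
So $S^{(k)}=\tilde S^{(k)}/E\tilde S^{(k)}$ has mean one and converges to $S$ in $L^2$.

Consider an always-busy server with service times distributed as $S^{(k)}$. Its number of remaining exponential phases is an irreducible finite continuous-time Markov chain. The renewal density is a constant multiple of the probability that one phase remains. It therefore converges exponentially fast to its limit, which is $1$. Thus $S^{(k)}$ satisfies (R).

The values of $c_S^2$ and $\kappa_2$ for $S^{(k)}$ converge to those for $S$. The same holds for $\kappa_1$, because $v\mapsto\min(v,1-v)^2$ is Lipschitz on $[0,1]$ and
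$$\int_0^\infty|H^{(k)}(x)-H(x)|\,dx\le\tfrac12E\big|(S^{(k)})^2-S^2\big|\to0 .$$

Let $W^{(k)}$ be the stationary wait with service law $S^{(k)}$ and the same arrivals. For fixed $m$, $\tau_0^m$ is continuous in the finitely many service times it involves, and $\tau_0^m\le\tau_0$ in each system. Fatou's lemma gives $E^0\tau_0^m\le\liminf_kEW^{(k)}$. Letting $m\to-\infty$ gives $EW\le\liminf_kEW^{(k)}$. So (2) passes to the limit.

**Proof of (3).** We have $ES^2=1+c_S^2$, and $E|S-S'|\le\sqrt2\,c_S$ by Cauchy–Schwarz. It remains to show that $\kappa_1\le0.18\,ES^2$.

Put $f(v)=0.36\,v-\min(v,1-v)^2$. Since $\int_0^\infty H=ES^2/2$, the substitution $v=H(x)$ gives
$$0.18\,ES^2-\kappa_1=\int_0^\infty f(H(x))\,dx=\int_0^1f(v)\,\ell(v)\,dv,\qquad \ell(v)=\frac1{P(S>H^{-1}(v))}.$$
These integrals converge absolutely, as $|f(v)|\le v$. The function $\ell$ is positive and nonincreasing, so each set $\{\ell>c\}$ is empty or an interval with left endpoint $0$. By the layer-cake formula, it suffices to show that $\Phi(z):=\int_0^zf\ge0$ for $z\in[0,1]$.

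For $z\le\frac12$, we have $\Phi(z)=0.18z^2-z^3/3\ge0$. For $z=\frac12+t$ with $0\le t\le\frac12$,
$$\Phi(z)=\tfrac1{300}-0.07t+0.68t^2-\tfrac13t^3\ \ge\ \tfrac1{300}-0.07t+\tfrac12t^2\ \ge\ \tfrac1{300}-0.00245>0 .$$
This completes the proof of Theorem 1. ∎

## 7. Lower bounds and consequences

### Proof of Theorem 2

Fix an integer $k\ge1$ and $\eta\in(0,1)$. The quantities $L,\rho,c_A,c_S$ do not depend on the time unit, so in this example we drop the normalisation $ES=1$. Take
$$A=k+1,\qquad S_j=n(k+1)+X_j,\qquad P(X_j=\pm1)=\tfrac12(1\mp\eta).$$
Then $1-\rho=\eta/(n(k+1))$, and (1) is equivalent to
$$EW\le\frac{1-\eta^2}{2n\eta\rho^2}. \tag{14}$$

Start the queue empty, and let $W_j$ be the wait of customer $j$. Customer $j+n$ cannot start before one of the customers $j,\dots,j+n-1$ has left. Therefore
$$W_{j+n}\ge\min_{0\le i<n}\big\{W_{j+i}+X_{j+i}+i(k+1)\big\}.$$
The terms with $i\ge1$ are at least $k$. Since also $W_{j+n}\ge0$,
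$$W_{j+n}\ge\min\{(W_j+X_j)^+,\,k\}.$$

So $W_1,W_{1+n},W_{1+2n},\dots$ dominates the random walk with steps $X_1,X_{1+n},\dots$, started at $0$ and confined to $\{0,\dots,k\}$. The limit law of this walk is proportional to $\theta^i$, where $\theta=(1-\eta)/(1+\eta)$. Each $W_j$ is stochastically at most $W$, so
$$EW\ge\frac{\sum_{i=0}^ki\,\theta^i}{\sum_{i=0}^k\theta^i}. \tag{15}$$

As $k\to\infty$, we have $\rho\to1$, and the right side of (15) tends to $(1-\eta)/(2\eta)$. Its ratio to the right side of (14) tends to $n/(1+\eta)$. Taking $\eta$ small proves the theorem. ∎

For a concrete instance, take four servers and interarrival time $2$. Let the service time be $7$ with probability $3/4$ and $9$ otherwise. Then (15) gives $L\ge1/8$, whereas (1) asserts $L\le8/75$.

### Proof of Theorem 3

By (3), $\kappa\le1.5\,c_S$ when $c_S\le0.2$, and $\kappa\le0.9\,c_S+0.18\,c_S^2$ when $c_S\ge0.2$. So (2) gives
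$$(1-\rho)L\le\tfrac12\big(c_A^2+1.5\,c_S+1.18\,c_S^2\big).$$
This proves the upper bound.

For the lower bound, (F5) and Fatou's lemma give $\Psi(\alpha,\beta)\ge(\alpha^2+\beta^2)/2$. This suffices when $\beta=0$ or $\beta\ge1$.

For $0<\beta<1$, use the example above with $k=1$, $\eta=\frac12$ and $n=\lceil1/\beta\rceil\le2/\beta$. It has
$$c_A=0,\qquad c_S=\frac{\sqrt3}{4n-1}\le\beta,\qquad 1-\rho=\frac1{4n},\qquad L\ge\frac18 .$$
Hence $\Psi(\alpha,\beta)\ge1/(32n)\ge\beta/64$. The two lower bounds together give $\alpha^2+\beta^2+\beta\le66\,\Psi(\alpha,\beta)$. ∎

### Proof of Corollary 4

The first claim follows from (2) and Markov's inequality.

For the second, we compare with a queue that has fewer servers, as in [14]. Let $k=\lfloor\delta/2\rfloor$, which lies in $[\delta/4,\delta/2]$ because $\delta\geq2$. Feed the same input to $n-k$ servers. This queue is stable, and by (5) its number in system $N'$ satisfies $N'\ge N$. So $N\ge n$ implies that its queue length $Q'$ is at least $k$. By Theorem 1,
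$$P(N\ge n)\le\frac{EQ'}k\le\frac{K(n-k)}{k(\delta-k)}\le\frac{16Kn}{3\delta^2}. \qquad ∎$$

## 8. What remains open

We do not claim that the constant $0.18$ is optimal. The counterexamples use deterministic arrivals, so (1) may still hold for all $M/GI/n$ queues, as Li and Goldberg conjecture. Theorem 1 proves this for IMRL service times, but for general service times only up to the factor $1.18$.
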